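\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\val}{val}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}

\title{Fully Dynamic Matching:\\ Beyond $2-\sqrt{2}$ in Polylog Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of estimating the maximum matching size of an $n$-vertex graph while edges are inserted and deleted.

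With $\poly(\log n)$ time per update, the best known approximation is $2-\sqrt2-\epsilon\sim 0.585$. It was obtained for bipartite graphs by Behnezhad [SODA'23] and by Bhattacharya, Kiss, Saranurak, and Wajc [SODA'23], and for all graphs by Azarmehr, Behnezhad, and Roghani [SODA'24]. The same constant is the record for two-pass semi-streaming algorithms. The last of these papers asks whether it can be surpassed in either model.

We show that it can be surpassed in both. We maintain a $0.6$-approximation of the maximum matching size of a general graph in $\poly(\log n)$ worst-case update time, against an adaptive adversary. We also give a deterministic two-pass algorithm that finds a $0.6$-approximate matching in $O(n)$ words of space. Both bounds are new even for bipartite graphs.
\end{abstract}

\section{Introduction}

In the fully dynamic matching problem, a graph on $n$ vertices changes one edge at a time, and an algorithm has to keep track of a large matching or of its size. A central question is how good an approximation is possible in $\poly(\log n)$ time per update. Maintaining a maximal matching gives a ratio of $1/2$ \cite{BGS}. For the \emph{size} of the matching, Behnezhad \cite{Beh23} and Bhattacharya, Kiss, Saranurak, and Wajc \cite{BKSW} went above $1/2$, and reached $2-\sqrt2-\epsilon$ on bipartite graphs. Azarmehr, Behnezhad, and Roghani \cite{ABR} then obtained $2-\sqrt2-\epsilon$ on all graphs.

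To our knowledge, no better ratio has since been achieved in polylogarithmic time. Later work gives $(1-\epsilon)$-approximations, but with update times that are polynomial \cite{BKS} or that depend on the unknown density of (ordered) Ruzsa--Szemer\'edi graphs \cite{BG,AKK}.

\paragraph{The $(2-\sqrt2)$ barrier:} The algorithms of \cite{Beh23,BKSW,ABR} imitate two-pass streaming algorithms in the style of Konrad, Magniez, and Mathieu \cite{KMM}. The first pass finds a maximal matching, and is simulated by a dynamic data structure. The second pass greedily collects edges that may augment this matching, and is simulated by the sublinear-time algorithm of \cite{Beh21}.

For two passes, $2-\sqrt2$ was reached by Konrad \cite{Kon18} on bipartite graphs and by \cite{ABR} in general. Konrad and Naidu \cite{KN21} proved it optimal for a natural class of algorithms of the above form. It is still listed as the state of the art by Assadi, Jiang, and Xiang \cite{AJX}, who show that a single pass cannot beat $1/2$. Whether $2-\sqrt2$ can be exceeded, dynamically or in two passes, is posed as an open question in \cite{ABR}.

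\paragraph{Our contribution:} We answer this question positively in both models.

\begin{theorem}[Formalized as Theorem~\ref{thm:formal}]\label{thm:dynamic}
There is a randomized algorithm that maintains a $0.6$-approximation of the maximum matching size of a fully dynamic general graph. It has $\poly(\log n)$ worst-case update time and works against adaptive adversaries.
\end{theorem}

\begin{theorem}\label{thm:stream}
There is a deterministic two-pass streaming algorithm that uses $O(n)$ words of space and outputs the edges of a $0.6$-approximate maximum matching of a general graph.
\end{theorem}

The main change is in the first pass. Instead of one maximal matching, we compute several greedy $b$-matchings whose capacities are skewed by different amounts. A linear program over the stored edges then decides, vertex by vertex, how much capacity to hand to the second pass. By \cite{AJX}, the first pass need not contain a better-than-half matching. The gain comes from knowing better where the second pass should look.

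\paragraph{Going beyond $0.6$-approximations:} Our proof gives the ratio $0.6009-\epsilon$, and we do not claim that this is optimal, even for our method. The constant factors in time and space are very large. The result one would most like is a $(1-\epsilon)$-approximation of the size in polylogarithmic update time. We neither prove nor refute this, and even $2/3$ remains open. For two-pass semi-streaming algorithms, ratios above $8/9$ are ruled out by \cite{KN24}.

\paragraph{Paper organization:} Section~\ref{sec:overview} explains the ideas and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:stream} proves Theorem~\ref{thm:stream}, through a lemma that tolerates errors in every step of the algorithm. Section~\ref{sec:dynamic} carries out these steps dynamically and proves Theorem~\ref{thm:dynamic}.

\section{Technical Overview}\label{sec:overview}

Replace every edge by two opposite arcs. Allow each vertex to send $P$ units and to receive $Q$ units, and add weight to arcs greedily. A standard count (see \cite{KMM,BKSW}) shows that the total weight is at least $2\mu(G)\cdot h(P,Q)$, where $h(P,Q)=PQ/(P+Q)$. Both of our passes consist of a constant number of such greedy runs. The task is to combine them into one fractional matching.

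\paragraph{First challenge: sharing the capacity of a vertex.} A convex combination of runs on the whole graph gives only $1/2$. We combine the runs by a linear program instead. The program builds a fractional matching from the first-pass edges. It also earns a reward $h(P,Q)$ whenever a vertex reserves $P$ units to send, or $Q$ units to receive, in a second-pass run.

The dual program assigns each vertex a price $y_v\in[0,1]$, and these prices fractionally cover the first-pass edges. So for any threshold $t$, every first-pass arc $(a,b)$ has $y_a\ge t$ or $y_b\ge 1-t$. In the analysis, a first-pass run can therefore be charged to its tails at price level $t$ and to its heads at level $1-t$. A second-pass sender reserves its $P$ units only if its price is below $h(P,Q)/P$, so the reservation occupies only the levels below that value. Receivers behave similarly. We obtain a guarantee whenever the total use of every level is at most $1$. Different runs can use different levels, and this is the source of the improvement.

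For example, take one second-pass run with $(P,Q)=(\frac5{12},\frac14)$, for which $h=\frac5{32}$. It occupies $\frac23$ of each level in $[0,\frac38]$ and $\frac14$ of each level in $[\frac38,\frac58]$. The remaining room fits a first-pass run with capacities $(\frac13,1)$ for $t\in[0,\frac38]$, and one with capacities $(\frac34,\frac34)$ for $t\in[\frac38,\frac12]$. This yields
\[
2\left(\tfrac5{32}+\tfrac38\cdot\tfrac14+\tfrac18\cdot\tfrac38\right)=\tfrac{19}{32}>2-\sqrt2 .
\]
Our actual algorithm uses more runs. It also uses a maximal set $W$ of arcs with out-degrees at most $1$ and in-degrees at most $3$. A vertex with no outgoing arc in $W$ has only neighbors of in-degree $3$, so one of the second-pass runs can be confined to these two kinds of vertices.

Using a program on the first batch of edges to prepare for later ones is in the spirit of the matching skeleton of \cite{GKK} and of two-stage matching \cite{FNS}. Thresholding a fractional cover is classical.

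\paragraph{Second challenge: odd sets.} Following \cite{ABR}, we keep greedy weights tiny on each arc, and add weight to stored edges of an optimal matching only in the analysis. A new difficulty is that the linear program needs some heavy edges too, and it does not know the optimal matching. We let it use heavy arcs of total weight at most $1/5$ out of each vertex. This is enough for the dual bound, and little enough for the blossom inequalities.

\paragraph{Third challenge: spreading the weights dynamically.} A maximal matching on copies of the vertices may use the same edge many times. For the first pass we avoid this at query time. We read off the matching, temporarily delete its edges from the data structure, and repeat a constant number of times. For the second pass we use, as \cite{ABR} do, the tendency of random greedy to spread its choices. We give a short proof of the version we need.

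\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation:} The input is $G=(V,E)$ with $|V|=n$. We write $\mu(K)$ for the maximum matching size of a graph $K$, and $\mu=\mu(G)$. Each edge $ab$ has two \emph{arcs} $(a,b)$ and $(b,a)$. We fix a maximum matching $M^*$ of $G$ and let $A^*$ be the set of its $2\mu$ arcs. These arcs have distinct tails and distinct heads.

For nonnegative weights $f$ on arcs, $\out_f(v)$ and $\inn_f(v)$ are the weights leaving and entering $v$, and $|f|$ is the total weight. We also view $f$ as a weighting of edges, by adding up the two arcs of each edge. We write $|I|$ for the length of an interval $I$. Throughout, $\delta\le10^{-4}$ is a positive constant and $\eta=\delta^3/5$. The notation $\tO(\cdot)$ hides polylogarithmic factors and constants that depend on $\delta$.

\subsection{Computational Models}

A \emph{two-pass streaming algorithm} reads the edges twice in adversarial order. Its space is measured in words of $O(\log n)$ bits. A \emph{fully dynamic algorithm} starts from an empty graph and receives polynomially many edge insertions and deletions. It is an $\alpha$-approximation if its estimate after each update lies in $[\alpha\mu,\mu]$. An \emph{adaptive} adversary may choose each update after seeing the previous outputs.

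\subsection{Background on Matchings and Linear Programs}

A \emph{fractional matching} is a nonnegative edge weighting $X$ with weight at most $1$ at each vertex. We write $X(S)$ for the weight of the edges inside $S\subseteq V$.

\begin{proposition}[\cite{Edmonds}]\label{prop:blossom}
If $X$ is a fractional matching of $K$ and $X(S)\le(|S|-1)/2$ for every odd set $S$ with $|S|\le1/\delta$, then $\mu(K)\ge(1-\delta)|X|$.
\end{proposition}

Indeed, $(1-\delta)X$ also satisfies the inequalities for larger odd sets, so it lies in Edmonds' matching polytope.

\begin{proposition}[\cite{Young}]\label{prop:packing}
Given a packing linear program with $N$ nonzero coefficients and $\beta>0$, a feasible solution with at least $1-\beta$ times the optimal value can be found in $N\cdot\poly(\log N,1/\beta)$ time.
\end{proposition}

\section{Warm-up: The Two-Pass Streaming Algorithm}\label{sec:stream}

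We first describe what we need from a greedy run. Recall that $h(P,Q)=PQ/(P+Q)$.

\begin{definition}\label{def:serve}
A \emph{request} is a tuple $R=(P,Q,\xi,\xi')$ with $P,Q\in(0,1]$ and $\xi,\xi'\in[0,1]^V$. A \emph{flow for $R$} is a nonnegative arc weighting $f$ with $\out_f(v)\le P\xi_v$ and $\inn_f(v)\le Q\xi'_v$ for all $v$. Put
\[
\val(R)=h(P,Q)\sum_{(a,b)\in A^*}\min(\xi_a,\xi'_b).
\]
A subgraph $K\subseteq G$ \emph{serves $R$ with error $\Delta$} if there is a flow $f=f^\circ+f^*$ for $R$ on the arcs of $K$, with $f^\circ,f^*\ge0$, such that:
\begin{itemize}
\item $f^\circ\le\eta$ on every arc;
\item $f^*$ is supported on $A^*$, and $f^*\le h(P,Q)$ on every arc;
\item $|f|\ge\val(R)-\Delta$.
\end{itemize}
\end{definition}

The algorithm has to find only $K$. The part $f^*$ exists only in the analysis. For a flow $f$ and $(a,b)\in A^*$, define the \emph{score}
\[
s_f(a,b)=\frac{Q\cdot\out_f(a)+P\cdot\inn_f(b)}{P+Q}.
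\]
The \emph{shortfall} of $(a,b)$ under $f$ is $\max\{0,\,h(P,Q)\min(\xi_a,\xi'_b)-s_f(a,b)\}$. The shortfall is at most $1$. It is at most $\beta$ if $\out_f(a)\ge P\xi_a-\beta$ or $\inn_f(b)\ge Q\xi'_b-\beta$.

\begin{claim}\label{clm:boost}
Let $f^\circ$ be a flow for $R$ on the arcs of $K$, with $f^\circ\le\eta$ on every arc. Then $K$ serves $R$ with error equal to the total shortfall under $f^\circ$ of the arcs $(a,b)\in A^*$ with $ab\notin K$.
\end{claim}
\begin{proof}
For $(a,b)\in A^*$ with $ab\in K$, let
\[
f^*(a,b)=\min\{h(P,Q),\ P\xi_a-\out_{f^\circ}(a),\ Q\xi'_b-\inn_{f^\circ}(b)\}.
\]
The arcs of $A^*$ have distinct tails and distinct heads. Hence $f=f^\circ+f^*$ is a flow for $R$, and $\sum_{A^*}s_f\le|f|$. Whichever term attains the minimum, the arc has shortfall $0$ under $f$. The other shortfalls do not increase. Summing over $A^*$ proves the claim.
\end{proof}

\paragraph{Parameters:} The first pass serves the requests $R_i=(p_i,q_i,\one,\one)$ for $i=1,\dots,4$, where $\one$ is the all-ones vector. The second pass serves four requests with capacities $(P_j,Q_j)$, for $j=0,\dots,3$. Write $h_i=h(p_i,q_i)$ and $\kappa_j=h(P_j,Q_j)$. Also write $u_j=\kappa_j/P_j$, so that $\kappa_j/Q_j=1-u_j$. The values are as follows; the intervals $I_i$ are used only in the analysis.
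\begin{center}
\begin{tabular}{c|cccc}
$i$&$I_i$&$p_i$&$q_i$&$h_i$\\\hline
1&$[0,0.2)$&0.073&0.259&$0.05694\ldots$\\
2&$[0.2,0.35)$&0.400&0.928&$0.27951\ldots$\\
3&$[0.35,0.45)$&0.569&0.837&$0.33872\ldots$\\
4&$[0.45,0.5]$&0.693&0.693&$0.3465$
\end{tabular}\qquad
\begin{tabular}{c|cccc}
$j$&$P_j$&$Q_j$&$\kappa_j$&$u_j$\\\hline
0&0.208&0.052&0.0416&0.2\\
1&0.080&0.020&0.016&0.2\\
2&0.169&0.091&0.05915&0.35\\
3&0.176&0.144&0.0792&0.45
\end{tabular}
\end{center}
From the tables,
\begin{equation}\label{eq:sums}
\sum_i|I_i|h_i\ge0.1045\qquad\text{and}\qquad\sum_j\kappa_j=0.19595 .
\end{equation}

The first pass also finds a set $W$ of arcs with out-degrees at most $1$ and in-degrees at most $3$. Let $V_0$ be the set of vertices with out-degree $0$ in $W$, and $V'_0$ the set of vertices with in-degree $3$. For $j\ge1$, let $V_j=V'_j=V$.

\paragraph{The linear program:} Let $H$ be the graph stored in the first pass. Each arc $e$ of $H$ has a light variable $x(e)\ge0$ and a heavy variable $z(e)\ge0$. There are also variables $\xi_{j,v}\in[0,1]$ for $v\in V_j$ and $\xi'_{j,v}\in[0,1]$ for $v\in V'_j$. Outside these sets, $\xi_{j,v}$ and $\xi'_{j,v}$ are $0$. With
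\[
\mathrm{pen}_j=\sum_{v\in V_j}(1-\xi_{j,v})+\sum_{v\in V'_j}(1-\xi'_{j,v}),
\]
the program is
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{maximize}\quad&\Phi=|x|+|z|-\sum_j\kappa_j\,\mathrm{pen}_j\\
\text{subject to}\quad&\out_{x+z}(v)+\inn_{x+z}(v)+\sum_j\bigl(P_j\xi_{j,v}+Q_j\xi'_{j,v}\bigr)\le1&&\text{for all }v,\\
&\out_z(v)\le1/5&&\text{for all }v,\\
&x(e)\le\eta&&\text{for all arcs $e$ of }H.
\end{aligned}
\end{equation}
We denote its optimal value by $\Phi^*$.

\begin{algorithm}[ht]
\caption{The two-pass algorithm}\label{alg:main}
\textbf{First pass:} find the arc set $W$, and a subgraph $H$ that contains $W$ and serves $R_1,\dots,R_4$.

\textbf{Between the passes:} compute a near-optimal solution $(x,z,\xi,\xi')$ of \eqref{eq:lp}.

\textbf{Second pass:} find a subgraph $B$ that serves $R'_j=(P_j,Q_j,\xi_j,\xi'_j)$ for $j=0,\dots,3$.

\Return a maximum matching of $H\cup B$.
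\end{algorithm}

An execution of Algorithm~\ref{alg:main} is \emph{$\Delta$-accurate} if the following three conditions hold.
\begin{enumerate}
\item All eight requests are served with error $\Delta$.
\item At most $\Delta$ arcs $(a,b)\in A^*$ have $a\in V_0$ and $b\notin V'_0$.
\item The solution of \eqref{eq:lp} is feasible and has $\Phi\ge\Phi^*-\Delta$.
\end{enumerate}

\begin{lemma}\label{lem:main}
In a $\Delta$-accurate execution, $\mu(H\cup B)\ge(0.6009-\delta)\mu-6\Delta$.
\end{lemma}

\paragraph{Proof outline:} Let $f_i=f_i^\circ+f_i^*$ and $g_j=g_j^\circ+g_j^*$ be the flows that Definition~\ref{def:serve} provides for $R_i$ and $R'_j$. Put
\[
X=x+z+\sum_jg_j .
\]
By the first constraint of \eqref{eq:lp}, $X$ is a fractional matching of $H\cup B$. Claim~\ref{clm:lp}, the main step, bounds $\Phi^*$ from below. Claim~\ref{clm:large} deduces that $X$ is large, and Claim~\ref{clm:round} rounds it.

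\begin{claim}\label{clm:lp}
It holds that $\Phi^*\ge\sum_i|I_i|\,|f_i|+\kappa_0|W|$.
\end{claim}
\begin{proof}
\emph{The dual.} Introduce nonnegative multipliers $y_v$, $\zeta_v$, and $\rho_e$ for the three families of constraints in \eqref{eq:lp}. The variables $x$ and $z$ give the dual constraints
\begin{equation}\label{eq:dualcons}
y_a+y_b+\rho_e\ge1\quad\text{and}\quad y_a+y_b+\zeta_a\ge1\qquad\text{for every arc $e=(a,b)$ of $H$}.
\end{equation}
A variable $\xi_{j,v}$ contributes to the Lagrangian
\[
\max_{0\le\xi\le1}\bigl(-\kappa_j(1-\xi)-y_vP_j\xi\bigr)=-\min(\kappa_j,P_jy_v)=-\int_0^{y_v}P_j\,\one[t<u_j]\,dt .
\]
The same holds for $\xi'_{j,v}$, with $Q_j$ and $1-u_j$ in place of $P_j$ and $u_j$. Define
\[
r_v(t)=\sum_j\Bigl(P_j\,\one[v\in V_j,\ t<u_j]+Q_j\,\one[v\in V'_j,\ t<1-u_j]\Bigr).
\]
By strong duality, there are multipliers satisfying \eqref{eq:dualcons} with
\begin{equation}\label{eq:dual}
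\Phi^*=\sum_v\int_0^{y_v}(1-r_v(t))\,dt+\frac15\sum_v\zeta_v+\eta\sum_e\rho_e .
\end{equation}
Since $r_v(t)=0$ for $t\ge1$, lowering a value $y_v>1$ to $1$ would preserve \eqref{eq:dualcons} and decrease \eqref{eq:dual}. So $y_v\le1$ for all $v$.

\smallskip
\emph{Charging the flows to price levels.} For $t\in[0,\frac12]$, define a weighting $\varphi_t$ of the arcs of $H$ by
\[
\varphi_t=f_1+0.247\cdot\one_W\quad\text{for }t\in I_1,\qquad\qquad\varphi_t=f_i\quad\text{for }t\in I_i,\ i\ge2 .
\]
Let $\ell_v(t)=\out_{\varphi_t}(v)$ for $t\le\frac12$, and $\ell_v(t)=\inn_{\varphi_{1-t}}(v)$ for $\frac12<t\le1$. For an arc $e=(a,b)$ of $H$, let $J_e=\{t:y_a\le t\le1-y_b\}$. For every $t$,
\[
1\le\one[t<y_a]+\one[1-t<y_b]+\one[t\in J_e].
\]
Multiply by $\varphi_t(e)$, sum over $e$, and integrate over $t\in[0,\frac12]$. As $0.2\cdot0.247=0.0494$, this gives
\begin{equation}\label{eq:charge}
\sum_i|I_i|\,|f_i|+0.0494\,|W|\ \le\ \sum_v\int_0^{y_v}\ell_v(t)\,dt+\int_0^{1/2}\sum_{e:\,t\in J_e}\varphi_t(e)\,dt .
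\end{equation}

\emph{The second term of \eqref{eq:charge}.} Both arcs of an edge are arcs of $H$. So for $e=(a,b)$, \eqref{eq:dualcons} shows that each of $\rho_e$, $\zeta_a$, $\zeta_b$ is at least $|J_e|$. In particular, the light parts $f_i^\circ$ contribute at most $\eta\sum_e\rho_e$ to this term.

We split the rest of $\varphi_t$ into a \emph{tail part}, with out-weight at most $1/5$ at each vertex, and a \emph{head part}, with in-weight at most $1/5$ at each vertex.
\begin{itemize}
\item For $t\in I_i$ with $i\ge2$, both parts are $f_i^*/2$. This works because $h_i\le2/5$.
\item For $t\in I_1$, the tail part is $0.2\cdot\one_W$ and the head part is $0.047\cdot\one_W+f_1^*$. This works because $3\cdot0.047+h_1<0.198$.
\end{itemize}
Let $Z_v=[y_v,y_v+\zeta_v]$. If $t\in J_{(a,b)}$, then $t\in Z_a$ and $1-t\in Z_b$. The tail parts therefore contribute at most $\frac15\sum_v|Z_v\cap[0,\frac12]|$, and the head parts at most $\frac15\sum_v|Z_v\cap[\frac12,1]|$. In total, the second term of \eqref{eq:charge} is at most $\frac15\sum_v\zeta_v+\eta\sum_e\rho_e$.

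\smallskip
\emph{The first term of \eqref{eq:charge}.} We check that for all $v$ and all but finitely many $t\in[0,1]$,
\begin{equation}\label{eq:levels}
\ell_v(t)+r_v(t)\le1+0.052\cdot\one[v\in V'_0,\ t<0.45].
\end{equation}
The following table bounds the terms on the left, in thousandths.
\begin{center}\small
\begin{tabular}{l|ccccccc}
range of $t$&$(0,.2)$&$(.2,.35)$&$(.35,.45)$&$(.45,.55)$&$(.55,.65)$&$(.65,.8)$&$(.8,1)$\\\hline
flows $f_i$&73&400&569&693&837&928&259\\
$W$ and $P_0$&247&0&0&0&0&0&741\\
$Q_0$&$\ast$&$\ast$&$\ast$&52&52&52&0\\
$P_1,Q_1$&100&20&20&20&20&20&0\\
$P_2,Q_2$&260&260&91&91&91&0&0\\
$P_3,Q_3$&320&320&320&144&0&0&0
\end{tabular}
\end{center}
The entry $247$ is valid because a vertex either has one outgoing arc in $W$, which uses $0.247$, or lies in $V_0$, which uses $P_0=0.208$. It never does both. The entries marked $\ast$ are exactly the last term of \eqref{eq:levels}. Without them, every column sums to $1000$, and \eqref{eq:levels} follows. Since $0.052\cdot0.45=0.0234$, the first term of \eqref{eq:charge} is at most
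\[
\sum_v\int_0^{y_v}(1-r_v(t))\,dt+0.0234\,|V'_0| .
\]

By \eqref{eq:dual}, the right side of \eqref{eq:charge} is thus at most $\Phi^*+0.0234\,|V'_0|$. Finally, $|V'_0|\le|W|/3$ and $0.0494-0.0234/3=0.0416=\kappa_0$.
\end{proof}

\begin{claim}\label{clm:large}
It holds that $|X|\ge0.6009\,\mu-6\Delta$.
\end{claim}
\begin{proof}
Let $N_j$ be the number of arcs $(a,b)\in A^*$ with $a\in V_j$ and $b\in V'_j$. For $j\ge1$ we have $N_j=2\mu$. At most $|W|$ arcs of $A^*$ have their tail outside $V_0$, so $N_0\ge2\mu-|W|-\Delta$.

For $\xi,\xi'\in[0,1]$ we have $\min(\xi,\xi')\ge1-(1-\xi)-(1-\xi')$. Applying this to the arcs counted by $N_j$ gives $\val(R'_j)\ge\kappa_j(N_j-\mathrm{pen}_j)$. Hence
\[
|X|\ge|x|+|z|+\sum_j\kappa_j(N_j-\mathrm{pen}_j)-4\Delta\ge\Phi^*+\sum_j\kappa_jN_j-5\Delta .
\]
Now use Claim~\ref{clm:lp} and $|f_i|\ge2\mu h_i-\Delta$. The terms $\kappa_0|W|$ cancel, and we are left with
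\[
|X|\ge2\mu\Bigl(\sum_i|I_i|h_i+\sum_j\kappa_j\Bigr)-\Bigl(5+\tfrac12+\kappa_0\Bigr)\Delta .
\]
By \eqref{eq:sums}, the coefficient of $\mu$ is at least $2(0.1045+0.19595)=0.6009$.
\end{proof}

\begin{claim}\label{clm:round}
It holds that $\mu(H\cup B)\ge(1-\delta)|X|$.
\end{claim}
\begin{proof}
Let $S$ be a set of $2s+1\le1/\delta$ vertices, with $s\ge1$. We bound the three kinds of weight inside $S$.
\begin{itemize}
\item The weighting $z$ contributes at most $|S|/5\le0.6s$.
\item At most $2s$ arcs of $A^*$ lie in $S$, so the $g_j^*$ contribute at most $2s\sum_j\kappa_j=0.3919s$.
\item The five light weightings $x,g_0^\circ,\dots,g_3^\circ$ contribute at most $5\eta|S|^2\le\delta$.
\end{itemize}
So $X(S)\le0.9919s+\delta\le s$, and Proposition~\ref{prop:blossom} applies.
\end{proof}

Lemma~\ref{lem:main} follows from Claims~\ref{clm:large} and~\ref{clm:round}.

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
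Take $\delta=10^{-4}$. To serve a request $(P,Q,\xi,\xi')$ in one pass, start from $f^\circ=0$. When an edge arrives, consider its two arcs in turn. Give an arc weight $\eta$, and store the edge, if $f^\circ$ remains a flow for the request. This stores $O(n/\eta)$ edges. An arc of $A^*$ whose edge is not stored has shortfall at most $\eta$. By Claim~\ref{clm:boost}, the request is served with error $2\eta\mu\le\delta\mu$. The four requests of each pass are handled in parallel.

We also build $W$ greedily in the first pass. By maximality, no arc of $G$ has its tail in $V_0$ and its head outside $V'_0$.

Program \eqref{eq:lp} has $N=O(n)$ variables. Rounding an optimal solution down to multiples of $\delta/N$ keeps it feasible and loses at most $\delta$. A solution this good can be found in $O(n)$ words by enumeration. (Proposition~\ref{prop:packing} finds one in polynomial time.)

If $\mu\ge1$, the execution is therefore $\delta\mu$-accurate, and Lemma~\ref{lem:main} gives $\mu(H\cup B)\ge(0.6009-7\delta)\mu\ge0.6\mu$. A maximum matching of the $O(n)$ stored edges can be computed in $O(n)$ words.
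\end{proof}

\section{The Fully Dynamic Algorithm}\label{sec:dynamic}

We now prove the following form of Theorem~\ref{thm:dynamic}.

\begin{theorem}\label{thm:formal}
For every fixed $\epsilon>0$, there is a randomized fully dynamic algorithm that maintains a $(0.6009-\epsilon)$-approximation of the maximum matching size of a general graph in $\poly(\log n)$ worst-case update time. The guarantees hold with high probability against an adaptive adversary.
\end{theorem}

As in \cite{Beh23,BKSW,ABR}, it suffices to produce an estimate on demand, in near-linear time and with a small additive error.

\begin{proposition}[{\cite[Lemma 4.1]{Beh23}}]\label{prop:reduction}
Suppose a data structure has worst-case update time $t_u(n)$, and answers a query in time $t_q(n,\epsilon)$ with a number $\widetilde\mu$ such that $\alpha\mu-\epsilon n\le\E[\widetilde\mu]\le\mu$. Then an $(\alpha-\epsilon)$-approximation of $\mu$ can be maintained, with high probability, in worst-case update time $\bigl(t_u(n)+t_q(n,\epsilon^2)/n\bigr)\cdot\poly(\log n,1/\epsilon)$. If the first data structure works against adaptive adversaries, so does the second.
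\end{proposition}

A matching of a graph $K$ is \emph{$\delta$-almost maximal} if it is maximal in a subgraph obtained by removing at most $\delta\mu(K)$ vertices from $K$.

\begin{proposition}[{\cite[Lemma 2.5]{BKSW}}]\label{prop:amm}
With high probability, a $\delta$-almost maximal matching can be maintained against an adaptive adversary in $\tO(1)$ worst-case update time.
\end{proposition}

\paragraph{The data structure:} Let $G^{k,k'}$ be the bipartite graph with $k$ \emph{tail copies} and $k'$ \emph{head copies} of every vertex. A tail copy of $a$ is adjacent to a head copy of $b$ exactly when $ab\in E$. We call such an edge a \emph{copy of the arc} $(a,b)$.

We run Proposition~\ref{prop:amm} on $G^{1,3}$ and on the four graphs $G^{1000p_i,\,1000q_i}$. We also keep $E$ in a search tree, so that adjacency can be tested in $O(\log n)$ time. An update to $G$ causes $O(1)$ updates to these structures, so it takes $\tO(1)$ time.

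On a query we simulate Algorithm~\ref{alg:main}. The graph $H$ and the solution of \eqref{eq:lp} are computed explicitly. The graph $B$ is only explored locally.

\subsection{Approximation Ratio}

In this subsection, the constant in $O(\delta n)$ is absolute. We assume that the five matchings are $\delta$-almost maximal whenever they are read. This holds with high probability.

\begin{claim}\label{clm:first}
In $\tO(n)$ time we can compute $W$ and $H$ so that:
\begin{itemize}
\item $H$ contains $W$, and its maximum degree is bounded by a function of $\delta$;
\item $H$ serves $R_1,\dots,R_4$ with error $O(\delta n)$;
\item at most $\delta n$ arcs $(a,b)\in A^*$ have $a\in V_0$ and $b\notin V'_0$.
\end{itemize}
\end{claim}
\begin{proof}
Consider a $\delta$-almost maximal matching in a subgraph of $G^{k,k'}$. Call an arc of $A^*$ \emph{missed} if one of its copies is present in the subgraph and has two unmatched endpoints. Such copies, one for each missed arc, are vertex-disjoint, and each of them contains a removed vertex. So at most $\delta kn$ arcs are missed.

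Let $W$ consist of the arcs that have a copy in the matching of $G^{1,3}$, and add their edges to $H$. An arc of $A^*$ from $V_0$ to $V\setminus V'_0$ is missed, which proves the last item.

Now fix $i$ and let $L=\lceil1/\eta\rceil$. We perform $L$ rounds on the structure for $G^{1000p_i,\,1000q_i}$. In each round we read its matching, and add to $H$ every edge of $G$ that has a matched copy. We then delete all copies of both arcs of these edges from the structure. After the last round we reinsert everything we deleted. This takes $O(Ln)$ updates. They depend on the structure's output, which Proposition~\ref{prop:amm} permits. Each round raises the degrees in $H$ by at most $2000$.

Each round defines a flow for $R_i$, by giving an arc weight $1/1000$ for each of its matched copies. Let $f^\circ$ be the average of these $L$ flows. An arc is used in at most one round, so $f^\circ\le1/L\le\eta$.

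Take $(a,b)\in A^*$ with $ab\notin H$. All of its copies are present in every round. In a round where it is not missed, all tail copies of $a$ or all head copies of $b$ are matched, so its score in that round is at least $h_i$. Scores are linear in the flow. Hence its shortfall under $f^\circ$ is at most the fraction of rounds in which it is missed. These fractions sum to at most $1000\delta n$, and Claim~\ref{clm:boost} finishes the proof.
\end{proof}

Adding the constant $\sum_j\kappa_j(|V_j|+|V'_j|)$ to its objective turns \eqref{eq:lp} into a packing program. It has $\tO(n)$ nonzero coefficients, and its optimum is at most $n$. Proposition~\ref{prop:packing} therefore gives, in $\tO(n)$ time, a feasible solution with $\Phi\ge\Phi^*-\delta n$.

\paragraph{The second pass:} Choose an integer $k\ge1/\delta$, depending only on $\delta$, such that $\tau=\lfloor\eta k\rfloor$ satisfies
\begin{equation}\label{eq:k}
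2k(1+\delta^2)^{-\tau}\le\delta .
\end{equation}
Consider one second-pass request $R'_j=(P,Q,\xi,\xi')$. Let $\Gamma$ be the bipartite graph with $\lfloor kP\xi_v\rfloor$ tail copies and $\lfloor kQ\xi'_v\rfloor$ head copies of each vertex $v$, joined as before. Call its vertex set $U$, and let $N=|U|\le2kn$.

We can test adjacency in $\Gamma$, but we do not have its adjacency lists. We therefore use a construction from \cite{Beh21}. The graph $\Gamma^+$ contains $U$, a second copy $U'=\{u':u\in U\}$, and $\lceil N/\delta\rceil$ private leaves attached to each vertex of $U'$. For distinct $u,v\in U$, it has the edges $uv$ and $u'v'$ if $uv\in\Gamma$, and the edges $uv'$ and $u'v$ otherwise. All degrees in $\Gamma^+$ are known, and any entry of an adjacency list can be found with one adjacency test in $G$.

Let $\widetilde B_j$ be the greedy maximal matching of $\Gamma^+$ for a uniformly random edge order $\pi_j$. Let $B_j$ consist of the edges of $G$ that have a copy in $\widetilde B_j$ with both endpoints in $U$. Finally, let $B=\bigcup_jB_j$. Every vertex has degree at most $8k$ in $B$.

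\begin{claim}\label{clm:second}
The graph $B_j$ serves $R'_j$ with an error whose expectation over $\pi_j$ is at most $5\delta n$.
\end{claim}
\begin{proof}
Let $m(e)$ be the number of copies of the arc $e$ in $\widetilde B_j$ that lie inside $U$. Put $f^\circ(e)=\min(m(e),\tau)/k$. This is a flow for $R'_j$ on the arcs of $B_j$, and $f^\circ\le\eta$.

Call a vertex of $U$ \emph{lost} if it is matched into $U'$. If the first edge of $\pi_j$ at a vertex of $U'$ goes to a leaf, then that edge is taken. This happens with probability at least $1-\delta$. So the expected number of lost vertices is at most $\delta N\le2\delta kn$.

View the greedy process as repeatedly choosing a uniformly random edge with two free endpoints. Fix $e=(a,b)\in A^*$. Say that $e$ is \emph{open} as long as no copy of it has been chosen, $a$ has at least $\delta k$ free tail copies, and $b$ has at least $\delta k$ free head copies. Once $e$ stops being open it never becomes open again, and by maximality it is not open at the end. A \emph{rival} is any other arc with tail $a$ or head $b$. Call $e$ \emph{bad} if copies of a single rival are chosen in more than $\tau$ steps that begin with $e$ open.

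While $e$ is open, it has at least $\delta^2k^2$ available copies, and a given rival has at most $k^2$. Conditioned on a step choosing one of these two arcs, it chooses the rival with probability at most $1/(1+\delta^2)$. If it chooses $e$, then $e$ stops being open. So once a rival has been chosen for the first time, the probability that it is chosen $\tau$ more times while $e$ is open is at most $(1+\delta^2)^{-\tau}$. At most $2k$ distinct rivals are ever chosen. A union bound over them, in order of first appearance, together with \eqref{eq:k}, shows that $e$ is bad with probability at most $\delta$.

Suppose that $e$ is not bad and $ab\notin B_j$. Consider the first moment at which $e$ is not open. By symmetry, assume that $a$ then has fewer than $\delta k$ free tail copies. More than $kP\xi_a-1-\delta k$ of its tail copies are matched at this moment. Each of them is lost or is matched through a rival, and no rival has yet been chosen more than $\tau$ times. Hence
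\[
\out_{f^\circ}(a)\ge P\xi_a-2\delta-\lambda_e/k,
\]
where $\lambda_e$ is the number of lost tail copies of $a$ and lost head copies of $b$. So the shortfall of $e$ is at most $2\delta+\lambda_e/k$.

A bad arc has shortfall at most $1$. Each lost vertex is counted in at most one $\lambda_e$, and $|A^*|\le n$. The expected error in Claim~\ref{clm:boost} is thus at most $\delta n+2\delta n+2\delta n$.
\end{proof}

The simulated execution is therefore $\Delta$-accurate for a random $\Delta$ with $\E[\Delta]=O(\delta n)$. For instance, we may take $\Delta$ to be the sum of all the errors above. Lemma~\ref{lem:main} gives
\begin{equation}\label{eq:expect}
\E[\mu(H\cup B)]\ge0.6009\,\mu-O(\delta n).
\end{equation}

\subsection{Implementation and Update Time Analysis}

It remains to estimate $\mu(H\cup B)$ without constructing $B$. We do this as in \cite{ABR}, by combining two local algorithms.

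\begin{proposition}[{\cite[Theorem 3.5 and its implementation]{Beh21}}]\label{prop:oracle}
Let $K$ be a graph with $n'$ vertices and $m'$ edges, given by degree and adjacency-list queries, and let $\pi$ be a uniformly random order of its edges. The edge covering a vertex $v$ in the greedy matching for $\pi$, if there is one, can be found in time $(T(v,\pi)+1)\cdot\poly(\log n')$ with high probability, where $\sum_v\E_\pi[T(v,\pi)]=O(m'\log n')$.
\end{proposition}

The implementation does not write down $\pi$. It reveals random edge ranks on demand, and lists the edges at any vertex in order of rank at polylogarithmic amortized cost. If the revealed ranks are kept, it answers several queries for the same $\pi$, and their costs add up. It is used in this way in \cite{ABR} as well.

\begin{proposition}[\cite{NO}; see also \cite{Harris}]\label{prop:local}
For all constants $d$ and $\delta>0$, there are a constant $q$ and a randomized algorithm with the following property. Given the radius-$q$ neighborhood of a uniformly random vertex in an $n$-vertex graph $K$ of maximum degree at most $d$, it outputs in $\tO(1)$ time a bit whose expectation lies in $[2\mu(K)/n-\delta,\ 2\mu(K)/n]$.
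\end{proposition}

\begin{lemma}\label{lem:query}
A query can be answered in $\tO(n)$ time with a number $\widetilde\mu$ such that
\[
0.6009\,\mu-O(\delta n)\le\E[\widetilde\mu]\le\mu .
\]
\end{lemma}
\begin{proof}
Compute $W$, $H$, and the solution of \eqref{eq:lp}, and index the vertex copies of the four graphs $\Gamma$. This takes $\tO(n)$ time. The maximum degree of $H\cup B$ is at most a constant $d\ge2$ that depends only on $\delta$. Let $q$ be the constant from Proposition~\ref{prop:local}.

Choose a uniformly random $v\in V$, and explore its radius-$q$ neighborhood in $H\cup B$. To list the edges of $B$ at a vertex $u$, apply Proposition~\ref{prop:oracle} to every copy of $u$ in each of the four graphs $\Gamma^+$. Let $c(u)$ be the sum of $T(\cdot,\pi_j)+1$ over these copies. Each $\Gamma^+$ has $\tO(n^2)$ edges, so $\E[\sum_uc(u)]=\tO(n^2)$.

For every choice of the orders $\pi_j$, a vertex lies in the radius-$q$ neighborhoods of at most $d^{q+1}$ vertices. The sum of $c(u)$ over the explored neighborhood therefore has expectation at most
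\[
\frac{d^{q+1}}{n}\,\E\Bigl[\sum_uc(u)\Bigr]=\tO(n).
\]
By Markov's inequality, there is a time limit of $\tO(n)$ that the exploration exceeds with probability at most $\delta$. If it is exceeded, we return $0$. Otherwise we return $n/2$ times the bit from Proposition~\ref{prop:local}.

Since $H\cup B\subseteq G$, we have $\E[\widetilde\mu]\le\mu$. In the other direction, $\E[\widetilde\mu]\ge\E[\mu(H\cup B)]-\delta n$, and \eqref{eq:expect} applies. The failure probability of Proposition~\ref{prop:amm} changes this lower bound by $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
For any constant additive accuracy, Lemma~\ref{lem:query} with a small enough constant $\delta$ gives a data structure with $\tO(1)$ worst-case update time and $\tO(n)$ query time. It works against an adaptive adversary: the structures of Proposition~\ref{prop:amm} do, and all other random choices are made afresh in each query. Apply Proposition~\ref{prop:reduction} with $\alpha=0.6009$.
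\end{proof}

Theorem~\ref{thm:dynamic} is the case $\epsilon=0.0009$.

\end{document}
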